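\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newenvironment{assumption}[1]{\begin{quote}\textbf{(#1)}\ }{\end{quote}}
\newcommand{\as}[1]{\textup{\textbf{(#1)}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\St}{\mathscr S}
\newcommand{\tw}{\mathsf t}

\begin{document}

\title[The Meissner Effect in Tight Binding BCS Models]
{The Meissner Effect and Flux Quantisation in\\ Tight Binding BCS Models}
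\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The defining magnetic property of a superconductor is that it expels weak
fields. We prove this for global minimisers of the BCS free energy of a tight
binding model with on-site attraction, coupled to its own magnetic field
through a small but fixed charge. Below a field strength that is independent of
the size of the sample, the field decays exponentially away from the surface.
The estimates allow for disorder and are uniform from zero temperature up to any
temperature below the critical one. For a hollow cylinder, we also show that
the enclosed flux is a multiple of $hc/2e$ up to an exponentially small error.
\end{abstract}

\maketitle

\section{Introduction}

The theory of Bardeen, Cooper and Schrieffer (BCS) \cite{BCS} is the standard
microscopic description of superconductivity; see \cite{HS} for a mathematical
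review. Its tight binding version is the simplest one in which surfaces,
impurities and magnetic fields can be treated together. A basic task for such a
theory is to explain the Meissner effect: if a sample $\Lambda$ is placed in an
applied field $b$ below some threshold, then the total field $B$ in the state of
lowest free energy satisfies
\begin{equation}\label{eq:intro}
  |B(x)|\lesssim |b|\,e^{-\dist(x,\partial\Lambda)/\lambda},
\end{equation}
where neither the threshold nor the penetration depth $\lambda$ depends on the
size of $\Lambda$.

In the physics literature, \eqref{eq:intro} is inferred from the linear response
of a homogeneous state \cite{BCS,And58,Nambu,SWZ}. Such calculations do not
control the non-linear terms, nor do they exclude competing states that contain
vortices. Both issues are well understood in the macroscopic Ginzburg--Landau
theory \cite{SS}. However, the derivations of that theory from BCS theory in
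\cite{FHSS,DHM} apply close to the critical temperature and treat the magnetic
field as prescribed, so that it cannot be expelled. For self-generated fields,
Chenn and Sigal \cite{CS} construct vortex lattice solutions. Sewell
\cite{Sewell} rules out a uniform field by assuming off-diagonal long-range
order. The closest result known to us is due to Bru and de Siqueira Pedra
\cite{BP}. In a strong coupling model without hopping, they construct states
that carry screening currents and minimise the free energy per unit volume in
the thermodynamic limit. To the best of our knowledge, \eqref{eq:intro} has not
been proved for the minimisers of any BCS functional in which the field couples
to the motion of the electrons.

We prove it here, starting from an idea that Thomas \cite{Thomas} used to
establish the locality of site energies in self-consistent tight binding models.
A Combes--Thomas estimate for the Hamiltonian shows that the linearised
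self-consistency equation has exponentially decaying matrix entries. If this
\emph{stability operator} is invertible, then a second Combes--Thomas estimate
shows that the self-consistent response is exponentially localised. Related
results on electrostatic screening can be found in \cite{Levitt,CLT}.

Invertibility is a hypothesis in \cite{Thomas}, and it fails for the BCS gap
equation, because rotating the phase of the pair field costs no energy. We show
that it holds, modulo gauge transformations and uniformly in the sample, once the
gap equation is coupled to Amp\`ere's law. This is a form of the Anderson--Higgs
mechanism \cite{And63}. Moreover, our stability estimate is global rather than
infinitesimal, which allows us to exclude vortices.

\subsection{Summary of Results}
We treat simply connected samples in \S\ref{sec:meissner} and hollow cylinders
in \S\ref{sec:flux}.

\subsubsection*{The Meissner Effect}
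Theorem~\ref{thm:stab} is the global stability estimate. Its proof makes two
known zero-field principles quantitative: convexity in the squared modulus of the
pair field, which we take from the uniqueness theory of Bach, Lieb and Solovej
\cite{BLS}, and Lieb's reflection positivity in spin space \cite{Lieb89}.
Theorem~\ref{thm:meissner} states that the minimiser in a weak field is unique up
to gauge and satisfies \eqref{eq:intro}. The bound on $\lambda$ is inversely
proportional to the charge, as predicted by London theory. In these two theorems
the magnetic energy is summed over the sample, which is no restriction in two
dimensions.

\subsubsection*{Flux Quantisation}
Theorem~\ref{thm:flux} concerns a three-dimensional tube in an axial field, with
the magnetic energy summed over the whole ambient lattice. We show that the field
is expelled from the wall and that the enclosed flux is exponentially close to a
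multiple of $hc/2e$, odd multiples included. This is the effect observed in
\cite{DF,DN} and explained on physical grounds by Byers and Yang \cite{BY}.

\subsection{Notation}
A sample is a finite connected set $\Lambda\subset\mathbb Z^d$, $d\in\{2,3\}$.
Its edges and plaquettes (unit squares) are those with all vertices in $\Lambda$.
We fix an orientation and a base vertex for each of them. For sites, edges or
plaquettes $i,j$, we write $r_{ij}$ for the graph distance in $\Lambda$ between
their base vertices, and we define $\dist$ and the balls
$B_r(x)=\{y\in\Lambda: r_{xy}\le r\}$ accordingly. Note that
$\#B_r(x)\le(2r+1)^d$. The boundary $\partial\Lambda$ consists of the edges of
$\Lambda$ that lie on a unit square not contained in $\Lambda$.

A vector potential is a real function on oriented edges with $A_{yx}=-A_{xy}$.
Its circulation around a plaquette $p$ is $\curl A(p)$, the transpose of $\curl$
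is $\curl^*$, and $(\nabla\chi)_{xy}=\chi_x-\chi_y$.

We write $\|\cdot\|$ for the $\ell^2$ and operator norms, and $\|\cdot\|_{\rm F}$
for the Frobenius norm. An operator $X$ on $\mathbb C^\Lambda\otimes\mathbb C^2$
has $2\times2$ blocks $X_{xy}$, with trace $\tr X_{xy}$ and Frobenius norm
$|X_{xy}|$. It has \emph{range one} if $X_{xy}=0$ for $r_{xy}>1$. The Pauli
matrices are $\tau_1,\tau_2,\tau_3$.

The positive constants $c,C,\gamma$ may vary between occurrences. Unless stated
otherwise, they depend only on $d$, the interaction strength $U$, and the
constants in \as{G}, \as{TB} and \as{PAIR} below. Constants $C_q$ may also depend
on the charge $q$. No constant depends on the size of the sample or on the
temperature $T\in[0,T_0]$.

\section{Results: The Meissner Effect}\label{sec:meissner}

\subsection{Tight Binding BCS Model}
We require the sample to be simply connected in a quantitative sense.
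\begin{assumption}{G}
There is $\kappa>0$ such that every closed path of length $r$ in $\Lambda$ is the
boundary of an integer combination $\sum_pk_p\,p$ of plaquettes of $\Lambda$, all
within distance $\kappa r$ of the path, with $\sum_p|k_p|\le\kappa r^3$.
\end{assumption}
This holds with a universal $\kappa$ for every planar sample $\Lambda'$ whose
bounded faces are all plaquettes: take $k_p$ to be the winding number. By
projecting the path onto a layer, it also holds for all prisms
$\Lambda'\times\{1,\dots,L\}$, and in particular for all boxes.

The one-particle Hamiltonian, which includes the chemical potential, need not be
periodic.
\begin{assumption}{TB}
The matrix $h=(h_{xy})_{x,y\in\Lambda}$ is real and symmetric, and $h_{xy}=0$ if
$r_{xy}>1$. There is $M>0$ such that $|h_{xy}|\le M$ for all $x,y$, and
$|h_{xy}|\ge M^{-1}$ if $r_{xy}=1$.
\end{assumption}

Set $h^A_{xy}=h_{xy}e^{iA_{xy}}$. In these units the flux $hc/2e$ equals $\pi$.
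For a pair field $\Delta\colon\Lambda\to\mathbb C$, an attraction $U>0$ and a
temperature $T\ge0$, the Bogoliubov--de Gennes Hamiltonian and the electronic
free energy are
\begin{equation}\label{eq:F}
 H(\Delta,A)=\begin{pmatrix}h^A&\Delta\\ \overline\Delta&-h^{-A}\end{pmatrix},
 \qquad
 \F(\Delta,A)=\frac1U\|\Delta\|^2-\Tr g\big(H(\Delta,A)\big),
\end{equation}
where $g(E)=T\log(2\cosh(E/2T))$, and $g(E)=|E|/2$ if $T=0$. Given an applied
field $b$, which is a real function on plaquettes, and a charge $q>0$, we
minimise
\begin{equation}\label{eq:G}
 \G(\Delta,A)=\F(\Delta,A)+\frac1{2q^2}\|\curl A-b\|^2
\end{equation}
over all $\Delta$ and $A$. The Euler--Lagrange equations are the gap equation and
Amp\`ere's law. Both functionals are invariant under the gauge transformations
$(\Delta,A)\mapsto(e^{2i\chi}\Delta,A+\nabla\chi)$, so we may always take
$\Delta\ge0$.

\begin{remark}\label{rem:model}
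\textit{(i)} The usual BCS functional of a density matrix $0\le\Gamma\le1$ with
upper right block $\alpha$ is
\[
 \Tr[H(0,A)\Gamma]-U\sum_x|\alpha_{xx}|^2
 +T\Tr[\Gamma\log\Gamma+(1-\Gamma)\log(1-\Gamma)].
\]
Writing
$-U|\alpha_{xx}|^2=\min_{\Delta_x}(U^{-1}|\Delta_x|^2+2\re\overline{\Delta_x}\alpha_{xx})$
and minimising over $\Gamma$ first gives \eqref{eq:F}, so the two minimisation
problems are equivalent. Since $|\alpha_{xx}|\le\frac12$, this also shows that any
$\Delta$ with $\|\Delta\|_\infty>U/2$ can be replaced by one with
$\|\Delta\|_\infty\le U/2$ and strictly lower energy.

\textit{(ii)} In a planar sample satisfying \as{G}, every $A$ extends to
$\mathbb Z^2$ with arbitrarily prescribed $\curl A$ outside the sample. Including
the exterior magnetic energy therefore leads to the same problem. For $d=3$,
\eqref{eq:G} neglects the exterior energy. We include it in \S\ref{sec:flux}.
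\end{remark}

\subsection{The Superconducting Phase}
We assume that the BCS criterion for pairing holds throughout the sample. As in
Anderson's theory of dirty superconductors \cite{And59}, it involves only the
averaged density of states of $h$.
\begin{assumption}{PAIR}
There are $T_0,\theta,r_0>0$ such that, for all $x\in\Lambda$ and $r\ge r_0$,
\[
 \frac1{\#B_r(x)}\sum_{y\in B_r(x)}\nu_y\ge1+\theta,
 \qquad\text{where}\quad
 \nu_y=U\Big[\frac{\tanh(h/2T_0)}{2h}\Big]_{yy}.
\]
\end{assumption}

\begin{remark}\label{rem:Tc}
In a clean crystal, $h_{xy}=-1$ for neighbours and $h_{xx}=-\mu$, with $|\mu|<2d$.
The dispersion relation is $\varepsilon(k)=-2\sum_j\cos k_j-\mu$. For every $U>0$,
the critical temperature $T_c>0$ is defined by
\[
 U\int_{[-\pi,\pi]^d}\frac{\tanh(\varepsilon(k)/2T_c)}{2\varepsilon(k)}\,
 \frac{dk}{(2\pi)^d}=1.
\]
Let $T_0<T_c$ be arbitrary. We have $\nu_y\ge0$ everywhere. By polynomial
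approximation, $\nu_y$ tends to a bulk value larger than $1$ as
$\dist(y,\partial\Lambda)\to\infty$. Hence \as{PAIR} holds, with the same
constants, for all boxes with sufficiently long sides. By continuity it survives
weak disorder. It holds for every $h$ satisfying \as{TB} if $U$ is large enough.
\end{remark}

\subsection{Stability}
We call $u=(\Delta,A)$ \emph{real} if $\Delta$ is real, and regard it as a real
vector indexed by sites and edges. For $w=(\varphi,a)$, let
\[
 \N(w)=\|\varphi\|^2+\|\sin a\|^2+\|\curl a\|^2 .
\]
Under \as{G}, $\N(w)=0$ if and only if $\varphi=0$ and $a=\nabla\chi$ with $\chi$
taking values in $\pi\mathbb Z$. In that case $u+w$ is gauge equivalent to $u$.

\begin{theorem}[Global Stability]\label{thm:stab}
Assume \as{G}, \as{TB} and \as{PAIR}. There are constants
$\delta,\delta_1,c_0,q_0>0$ with the following property. For each $T\in[0,T_0]$
there is $u^0=(\Delta^0,0)$, with $\delta\le\Delta^0\le U/2$, such that
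\begin{equation}\label{eq:stab}
 \F(u)+\frac1{2q^2}\|\curl A\|^2-\F(u^0)\ge c_0\,\N(u-u^0)
\end{equation}
for all $q\le q_0$ and all real $u=(\Delta,A)$ with $-\delta_1\le\Delta\le U$.
\end{theorem}

In particular, $\F'(u^0)=0$, and the \emph{stability operator} satisfies
\begin{equation}\label{eq:S}
 \St:=\F''(u^0)+q^{-2}\curl^*\curl\ \ge\ 2c_0 .
\end{equation}
Here and below, $\curl$ acts on the edge components only.

\subsection{Expulsion of the Field}
Let $\Sigma$ be any set of edges containing the support of $\curl^*b$. For a
uniform applied field we may take $\Sigma=\partial\Lambda$.

\begin{theorem}[Meissner Effect]\label{thm:meissner}
Assume \as{G}, \as{TB} and \as{PAIR}. There are constants $q_0,c_*>0$, and for
each $q\le q_0$ constants $b_0=b_0(q)>0$ and $C_q$, such that the following holds
whenever $T\in[0,T_0]$ and $\|b\|_\infty\le b_0$.
\begin{itemize}
\item[(i)] The functional $\G$ has a global minimiser, unique up to gauge
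transformations.
\item[(ii)] In a suitable gauge, the minimiser $u^*=(\Delta^*,A^*)$ is real,
$\Delta^*\ge\delta/2$, and
\[
 |u^*_i-u^0_i|\le C_q\|b\|_\infty e^{-c_*q\dist(i,\Sigma)},\qquad
 |\curl A^*(p)|\le C_q\|b\|_\infty e^{-c_*q\dist(p,\Sigma)}
\]
for all sites and edges $i$ and all plaquettes $p$.
\item[(iii)] For all real $u=(\Delta,A)$ with $0\le\Delta\le U/2$, we have
$\G(u)-\G(u^*)\ge\frac12c_0\,\N(u-u^*)$.
\end{itemize}
\end{theorem}

Theorems~\ref{thm:stab} and \ref{thm:meissner} are proved in \S\ref{sec:proofs}.

\begin{remark}
A restriction on $b$ is necessary. For uniform $b$, comparison with a state having
$\curl A=b$ shows that minimisers satisfy $\|\curl A-b\|^2\le Cq^2\#\Lambda$, so a
strong field penetrates. A restriction on $q$ is also to be expected, since
lattice electrons may prefer a non-zero flux when magnetic energy is cheap
\cite{Lieb94}. We stress that $q$ stays fixed as the sample grows.
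\end{remark}

\section{Results: Flux Quantisation in Hollow Cylinders}\label{sec:flux}

\subsection{Tube Configurations}
We now work in the lattice $\mathbb X=\mathbb Z^2\times(\mathbb Z/L\mathbb Z)$,
with the sample
\[
 \Lambda=\{x\in\mathbb X: L\le\max(|x_1|,|x_2|)\le2L\}.
\]
The hole has cross-sectional area $4L^2$. The applied field $b$ equals a constant
$b_3$ on horizontal plaquettes and vanishes on the others. The vector potential is
defined on all edges of $\mathbb X$, and the energy is
\[
 \G^{\rm tube}(\Delta,A)=\F(\Delta,A)
 +\frac1{2q^2}\sum_{p\subset\mathbb X}|\curl A(p)-b(p)|^2 .
\]
In place of \as{G}, we assume:
\begin{assumption}{AX}
The matrix $h$ is invariant under translations in the $x_3$ direction.
\end{assumption}
No symmetry is imposed on $\Delta$ or $A$. As in Remark~\ref{rem:Tc}, clean tubes
satisfy \as{PAIR} for every $T_0<T_c$ and all large $L$.

\subsection{Quantisation of the Flux}

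\begin{theorem}[Flux Quantisation]\label{thm:flux}
Assume \as{TB}, \as{PAIR} and \as{AX}. There are constants $q_0,c_*,\delta>0$, and
for each $q\le q_0$ constants $b_0,L_0,C_q>0$, such that the following holds
whenever $T\in[0,T_0]$, $|b_3|\le b_0$ and $L\ge L_0$. The functional
$\G^{\rm tube}$ has global minimisers, and for each minimiser $(\Delta,A)$ there is
$m\in\mathbb Z$ such that:
\begin{itemize}
\item[(i)] $|\Delta|\ge\delta/2$, and for every plaquette $p$ of $\Lambda$,
\[
 |\curl A(p)|\le C_q(|b_3|+L^{-1/2})\,e^{-c_*q\dist(p,\partial\Lambda)};
\]
\item[(ii)] for every horizontal closed path $\ell$ in $\Lambda$, of length
$|\ell|$, that winds once anticlockwise around the hole,
\[
 \Big|\sum_{e\in\ell}A_e-\pi m\Big|
 \le C_q(|b_3|+L^{-1/2})\,|\ell|\,e^{-c_*q\dist(\ell,\partial\Lambda)};
\]
\item[(iii)] $|\pi m-4L^2b_3|\le\frac\pi2+C_q(L|b_3|+L^{-1/2})$.
\end{itemize}
\end{theorem}

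The proof is given in \S\ref{sec:proofs_flux}. If the applied flux $4L^2b_3$ equals
$\pi k$ for a fixed integer $k$, then (iii) forces $m=k$ for large $L$. Thus every
integer occurs, and the flux quantum is $hc/2e$ rather than $hc/e$.

\section{Conclusions}

We have derived two macroscopic signatures of superconductivity from the
minimisation of a microscopic free energy: \textit{(i)} weak fields are confined to
a surface layer whose thickness does not grow with the sample, and \textit{(ii)}
the flux through a thick tube is quantised. The stability of the electronic
structure, on which the locality argument rests, is a consequence of the BCS
pairing criterion when the charge is small.

Several questions remain open. Our proof uses the lattice and the on-site form of
the attraction, and so it does not cover the continuum functional of \cite{HS}. The
constants $q_0$ and $b_0$ are not sharp, and they degenerate as $T_0\uparrow T_c$.
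Finally, we do not treat the exterior field of a general three-dimensional body.
That field is enhanced near edges and corners, so a size-independent threshold
should require further assumptions on the shape.

\section{Proofs: The Meissner Effect}\label{sec:proofs}

We assume $0<T\le T_0$ until the last step, so that $\F$ is smooth. Assumption
\as{G} enters the estimates only through Lemma~\ref{lem:gauge}.

\subsection{Preliminaries}
Let $\bar M=(2d+1)M+2U$. We begin with the estimate of Combes and Thomas \cite{CT}.

\begin{lemma}[Resolvent Estimate]\label{lem:CT}
Let $H$ be Hermitian of range one with $\|H\|\le\bar M$, and let $\mathfrak d_0>0$.
If $\mathfrak d=\dist(z,\sigma(H))\ge\mathfrak d_0$, then
$|[(H-z)^{-1}]_{xy}|\le C\mathfrak d^{-1}e^{-\gamma r_{xy}}$, where $\gamma$ also
depends on $\mathfrak d_0$.
\end{lemma}
\begin{proof}
Conjugation by the function $e^{\gamma r_{\cdot y}}$ changes $H$ by at most
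$C\gamma$ in norm. If $C\gamma\le\mathfrak d_0/2$, the conjugated resolvent has norm
at most $2/\mathfrak d$.
\end{proof}

The next lemma is a form of the nearsightedness of insulators \cite{PK}. The
perturbation may be large and may close the gap, as happens in a vortex core.

\begin{lemma}[Nearsightedness]\label{lem:near}
Let $H$ and $W$ be Hermitian of range one, with $\|H\|\le\bar M$ and
$\sigma(H)\cap(-\mathsf g,\mathsf g)=\emptyset$ for some $\mathsf g\in(0,1]$. Let
$\phi\in\{g,g'\}$, and let $\mathrm D\phi[W]$ be the derivative of $\phi(H+tW)$ at
$t=0$. Then, for $r_{xy}\le1$,
\begin{align}
 |\mathrm D\phi[W]_{xy}|&\le C\sum_{x',y'}e^{-\gamma r_{xx'}}|W_{x'y'}|,
 \label{eq:near1}\\
 \big|\big[\phi(H+W)-\phi(H)-\mathrm D\phi[W]\big]_{xy}\big|
 &\le C\sum_{x',y'}e^{-\gamma r_{xx'}}|W_{x'y'}|^2,\label{eq:near2}
\end{align}
where $C$ and $\gamma$ also depend on $\mathsf g$.
\end{lemma}
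\begin{proof}
On $\pm\re z>0$, $g$ has the holomorphic extension
$\pm z/2+T\log(1+e^{\mp z/T})$. Let $\mathscr C$ be the boundary of the two
rectangles $\{\mathsf g/2\le|\re z|\le\bar M+1,\ |\operatorname{Im}z|\le1\}$. Then
$|\phi|\le C$ within distance $\mathsf g/4$ of $\mathscr C$, and
$|\phi(t)|\le C(1+|t|)$ on $\mathbb R$. With $\mathscr R_z=(z-H)^{-1}$, we have
\[
 \mathrm D\phi[W]=\frac1{2\pi i}\oint_{\mathscr C}\phi(z)\,
 \mathscr R_zW\mathscr R_z\,dz,
\]
and \eqref{eq:near1} follows from Lemma~\ref{lem:CT}.

Let $P_\lambda$ and $Q_t$ be the spectral projections of $H$ and $H+W$, and denote
divided differences by square brackets. Then
\[
 \phi(H+W)-\phi(H)=\sum_{\lambda,t}\phi[\lambda,t]P_\lambda WQ_t,\qquad
 \mathrm D\phi[W]=\sum_{\lambda,\lambda'}\phi[\lambda,\lambda']P_\lambda WP_{\lambda'}.
\]
Since $(t-\lambda')Q_tP_{\lambda'}=Q_tWP_{\lambda'}$, the difference of these two
expressions is
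\[
 \sum_{\lambda,t,\lambda'}\phi[\lambda,t,\lambda']P_\lambda WQ_tWP_{\lambda'}
 =\frac1{(2\pi i)^2}\oint_{\mathscr C}\oint_{\mathscr C}\mathscr R_zW
 \Big(\sum_t\phi[z,t,z']Q_t\Big)W\mathscr R_{z'}\,dz\,dz'.
\]
We claim that $|\phi[z,t,z']|\le C$ for $z,z'\in\mathscr C$ and $t\in\mathbb R$. If
$\dist(t,\mathscr C)\le\mathsf g/8$, this follows from Cauchy's formula on the
$\mathsf g/4$-neighbourhood of $\mathscr C$. Otherwise it follows from
$\phi[z,t,z']=(\phi[z,z']-\phi[t,z'])/(z-t)$. The operator in parentheses therefore
has norm at most $C$. If $\mathbf 1_x$ is the projection onto the site $x$, the left
hand side of \eqref{eq:near2} is thus at most
$C\sup_{z,z'}\|\mathbf 1_x\mathscr R_zW\|\,\|W\mathscr R_{z'}\mathbf 1_y\|$.
By Lemma~\ref{lem:CT}, and since $W$ has range one, the square of each factor is
bounded by the right hand side of \eqref{eq:near2}.
\end{proof}

For each $x\in\Lambda$, fix a spanning tree consisting of shortest paths from $x$.
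Let $A^{(x)}=A-\nabla\chi$ be the gauge transform of $A$ that vanishes on this tree.
If $A$ is integer valued, we may take $\chi$ to be integer valued. Define
\[
 \tw_x(A)=\sum_ee^{-\gamma r_{xe}}\min\{1,|A^{(x)}_e|^2\},\qquad
 \tw(A)=\sum_x\tw_x(A),
\]
where $\gamma$ is the smallest of the finitely many exponents obtained below from
Lemma~\ref{lem:near}.

\begin{lemma}[Local Gauges]\label{lem:gauge}
Under \as{G}, we have $\tw(A)\le C\|\curl A\|^2$.
\end{lemma}
\begin{proof}
The number $A^{(x)}_e$ is the circulation of $A$ along a closed path through $x$ of
length at most $2r_{xe}+2$. By \as{G}, it is bounded by
$C(1+r_{xe})^3|\curl A(p)|$ for some $p$ with $r_{xp}\le C(1+r_{xe})$. Hence
\[
 e^{-\gamma r_{xe}}|A^{(x)}_e|^2\le C(1+r_{xe})^6e^{-\gamma r_{xe}/2}
 \sum_pe^{-cr_{xp}}|\curl A(p)|^2 .
\]
Now sum over $e$, and then over $x$.
\end{proof}

Sums over $\omega$ will run over the Matsubara frequencies
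$\pi T,3\pi T,5\pi T,\dots$. The product formula for $\cosh$ gives
\begin{equation}\label{eq:mats}
 \Tr g(H)=\Tr g(0)+2T\sum_\omega\log\Big|\det\frac{H-i\omega}{\omega}\Big|,
 \qquad
 2T\sum_\omega\frac1{E^2+\omega^2}=\frac{\tanh(E/2T)}{2E}.
\end{equation}
The first series may be differentiated term by term. For
$H=H(\Delta,A)$ with $\|\Delta\|_\infty\le U$, we have
$(H-i\omega)^{-1}=i\omega^{-1}+\omega^{-2}H+O(\omega^{-3})$. By \as{TB}, we can
therefore fix a constant $\omega_1$ such that
\begin{equation}\label{eq:window}
 |[(H-i\omega)^{-1}]_{xy}|\ge c\qquad\text{for }r_{xy}\le1
 \text{ and }\omega\in I:=[\omega_1,\omega_1+4\pi T_0].
\end{equation}
The window $I$ contains at least $T_0/T$ Matsubara frequencies.

\subsection{The Field-Free State}
In this subsection $A=0$ and $\Delta\ge0$, so that $H=h\tau_3+\Delta\tau_1$ is real
and symmetric. For real $\omega$ we have
\begin{equation}\label{eq:accretive}
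 \tau_1(H-i\omega)=\Delta+K_\omega,\qquad\text{where }
 K_\omega=h\tau_1\tau_3-i\omega\tau_1=-K_\omega^* .
\end{equation}
Taking $\omega=0$ gives $\re\langle\psi,\tau_1H\psi\rangle\ge\min\Delta\,\|\psi\|^2$.
Hence, for any real symmetric $h$,
\begin{equation}\label{eq:gap}
 \sigma(H)\cap(-\min\Delta,\min\Delta)=\emptyset.
\end{equation}

Let $R=(\Delta+K_\omega)^{-1}=(H-i\omega)^{-1}\tau_1$. Since $H$ is symmetric,
$|R_{xy}|=|R_{yx}|$. From \eqref{eq:accretive} we obtain $R+R^*=2R\Delta R^*$, and
thus the Ward identity
\begin{equation}\label{eq:ward}
 \re\tr R_{xx}=\sum_y|R_{xy}|^2\Delta_y .
\end{equation}
We combine it with a Perron--Frobenius argument, much as in the stability analysis
of Dyson equations \cite{AEK}. Define the symmetric matrix
$\K^\Delta_{xy}=UT\sum_\omega|R_{xy}|^2$. By \eqref{eq:mats} and \eqref{eq:ward},
the derivatives of $\F$ with respect to $\Delta$ are
\begin{equation}\label{eq:derivs}
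 \partial_x\F=\frac2U\big(\Delta-\K^\Delta\Delta\big)_x,\qquad
 \partial_x\partial_y\F=\frac2U\delta_{xy}+2T\sum_\omega\re\tr(R_{xy}R_{yx}).
\end{equation}
Also, since $|g'|\le\frac12$, we have for every real $(\Delta,A)$ that
\begin{equation}\label{eq:lip}
 \big|\partial_x\F-2U^{-1}\Delta_x\big|=\big|\tr(\tau_1\,g'(H)_{xx})\big|\le1 .
\end{equation}
In particular, $\F(\cdot,0)$ has a minimiser $\Delta^0$ on $[0,\infty)^\Lambda$.

\begin{lemma}[Uniform Positivity]\label{lem:pos}
The minimiser $\Delta^0$ is a critical point of $\F(\cdot,0)$, and
$\delta\le\Delta^0\le U/2$ for a constant $\delta\in(0,1]$.
\end{lemma}
\begin{proof}
Write $\K=\K^{\Delta^0}$. If $\Delta^0_x=0$, then $\partial_x\F\ge0$ by minimality
and $\partial_x\F\le0$ by \eqref{eq:derivs}. So $\Delta^0$ is critical, that is,
$\Delta^0=\K\Delta^0$. By \eqref{eq:lip}, $\Delta^0\le U/2$. By \eqref{eq:window},
$\K_{xy}\ge c$ for neighbours, whence
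\begin{equation}\label{eq:harnack}
 \Delta^0_y\le C^{r_{xy}}\Delta^0_x\qquad\text{for all }x,y.
\end{equation}
Moreover,
\begin{equation}\label{eq:PF}
 \langle v,\K v\rangle\le\|v\|^2\qquad\text{for all }v\ge0 .
\end{equation}
Indeed, if $\Delta^0\ne0$, then it is strictly positive by \eqref{eq:harnack}, and
\eqref{eq:PF} is the Schur test. If $\Delta^0=0$, then \eqref{eq:PF} follows from
minimality, because \eqref{eq:derivs} gives
$\F(tv,0)-\F(0,0)=U^{-1}t^2\langle v,(1-\K)v\rangle+o(t^2)$.

To obtain estimates that are uniform in $T$, we discard the low frequencies. There
is a constant $\omega_*>0$ such that
\begin{equation}\label{eq:cut}
 2T\sum_{\omega\ge\omega_*}\frac1{E^2+\omega^2}\ge\frac{\tanh(E/2T_0)}{2E}
 \qquad\text{for }|E|\le\bar M,\ 0<T\le T_0 .
\end{equation}
If $\pi T\ge\omega_*$, this follows from \eqref{eq:mats}. Otherwise, the left hand
side is at least $\pi^{-1}\int_{3\omega_*}^\infty(E^2+\omega^2)^{-1}d\omega$. As
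$\omega_*\downarrow0$, this increases to $1/(2|E|)\in(0,\infty]$, which is strictly
larger than the right hand side. By compactness, a single $\omega_*$ works for all
$E$.

Let $\widehat\K$ be the part of $\K$ coming from $\omega\ge\omega_*$. Since
$T\sum_{\omega\ge\omega_*}\omega^{-2}\le C$, Lemma~\ref{lem:CT} gives
$\widehat\K_{yz}\le Ce^{-\gamma r_{yz}}$. The row sums satisfy
\[
 \sum_z\widehat\K_{yz}=UT\sum_{\omega\ge\omega_*}\frac1\omega
 \operatorname{Im}\tr[(H-i\omega)^{-1}]_{yy}
 \ge\nu_y-C\sum_ze^{-\gamma r_{yz}}\Delta^0_z .
\]
Here we compared $H$ with $h\tau_3$, using the resolvent identity and
Lemma~\ref{lem:CT}, and then applied \eqref{eq:cut}. Consequently, there is a
constant $s\in\mathbb N$ such that
\[
 \sum_{z\in B_s(y)}\K_{yz}\ge\nu_y-\frac\theta3-C\max_{B_s(y)}\Delta^0
 \qquad\text{for all }y.
\]
Fix $x$. Since balls grow polynomially, there is $r\in[r_0,C]$ with
$\#B_{r+s}(x)\le(1+\theta/3)\#B_r(x)$. Apply \eqref{eq:PF} to the indicator function
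of $B_{r+s}(x)$, and keep only the rows $y\in B_r(x)$. By \as{PAIR} and
\eqref{eq:harnack},
\[
 1+\frac\theta3\ge\frac{\#B_{r+s}(x)}{\#B_r(x)}\ge1+\frac{2\theta}3-C\Delta^0_x .
\]
Thus $\Delta^0_x\ge\theta/(3C)$.
\end{proof}

\begin{lemma}[Stability of the Modulus]\label{lem:convex}
There is a constant $c_1>0$ such that
$\F(\Delta,0)-\F(\Delta^0,0)\ge c_1\|\Delta-\Delta^0\|^2$ whenever $0\le\Delta\le U$.
\end{lemma}
\begin{proof}
First let $0<\Delta\le U$. Off the diagonal, we use
$|\tr(R_{xy}R_{yx})|\le|R_{xy}|^2$. On the diagonal, \eqref{eq:ward} gives
\[
 \re\tr(R_{xx}^2)+|R_{xx}|^2=\tfrac12|R_{xx}+R_{xx}^*|^2
 \ge(\re\tr R_{xx})^2\ge|R_{xx}|^4\Delta_x^2 .
\]
Insert these bounds in \eqref{eq:derivs}, and use \eqref{eq:window} and
$2|v_xv_y|\le v_x^2\Delta_y/\Delta_x+v_y^2\Delta_x/\Delta_y$. For real $v$ we obtain
\[
 \sum_{x,y}v_xv_y\,\partial_x\partial_y\F
 \ge\frac2U\big(\|v\|^2-\langle|v|,\K^\Delta|v|\rangle\big)+c\|\Delta v\|^2
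 \ge\sum_x\frac{v_x^2}{\Delta_x}\,\partial_x\F+c\|\Delta v\|^2 .
\]
Given $0\le\Delta\le U$, define $\Delta(t)=((1-t)(\Delta^0)^2+t\Delta^2)^{1/2}$. For
$t<1$ it is positive and satisfies $\ddot\Delta(t)=-\dot\Delta(t)^2/\Delta(t)$. The
last inequality, with $v=\dot\Delta(t)$, yields
\[
 \frac{d^2}{dt^2}\F(\Delta(t),0)\ge c\|\Delta(t)\dot\Delta(t)\|^2
 =\frac c4\|\Delta^2-(\Delta^0)^2\|^2\ge\frac{c\delta^2}4\|\Delta-\Delta^0\|^2 .
\]
The first derivative vanishes at $t=0$, so the claim follows by integration.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}: Global Stability}
It remains to control the vector potential. We do so by comparison with a system in
which the two spin species carry opposite charges, so that the pairs are neutral.

\begin{lemma}[Diamagnetic Inequality with Remainder]\label{lem:dia}
Let $0<\delta_1\le1$ and $\delta_1\le\Delta\le U$. Then, for all $A$,
\[
 \F(\Delta,A)\ge\F(\Delta,0)+c\|\sin A\|^2-C\,\tw(A),
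\]
where the constants also depend on $\delta_1$.
\end{lemma}
\begin{proof}
Put $h_1=h^A$ and $h_2=h^{-A}$, and define
\[
 H_{jk}=\begin{pmatrix}h_j&\Delta\\ \Delta&-h_k\end{pmatrix},\qquad
 X_j=\Delta^{1/2}(h_j-i\omega)^{-1}\Delta^{1/2}.
\]
Then $H_{12}=H(\Delta,A)$, while $H_{22}=\overline{H_{11}}$ has the same spectrum as
$H_{11}$. Taking a Schur complement gives
\begin{equation}\label{eq:schur}
 |\det(H_{jk}-i\omega)|
 =|\det(h_j-i\omega)|\,|\det(h_k-i\omega)|\,|\det(1+X_k^*X_j)| .
\end{equation}
Consider the isometries
\[
 V_j=\begin{pmatrix}1\\X_j\end{pmatrix}(1+X_j^*X_j)^{-1/2},\qquad
 V_2^\perp=\begin{pmatrix}-X_2^*\\1\end{pmatrix}(1+X_2X_2^*)^{-1/2}.
\]
The ranges of $V_2$ and $V_2^\perp$ are orthogonal complements. Thus $Z=V_2^*V_1$ and
\[
 Y=(V_2^\perp)^*V_1=(1+X_2X_2^*)^{-1/2}(X_1-X_2)(1+X_1^*X_1)^{-1/2}
\]
satisfy $Z^*Z+Y^*Y=1$. By \eqref{eq:schur},
\[
 \frac{|\det(H_{12}-i\omega)|^2}{|\det(H_{11}-i\omega)|\,|\det(H_{22}-i\omega)|}
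 =|\det Z|^2=\det(1-Y^*Y)\le e^{-\|Y\|_{\rm F}^2}.
\]
We have
$X_1-X_2=\Delta^{1/2}(h_1-i\omega)^{-1}(h_2-h_1)(h_2-i\omega)^{-1}\Delta^{1/2}$.
For $\omega\in I$, every factor of $Y$ other than $h_2-h_1$ has an inverse of norm
at most $C$. Hence $\|Y\|_{\rm F}\ge c\|h_1-h_2\|_{\rm F}\ge c\|\sin A\|$, by
\as{TB}. Summing over $\omega$ in \eqref{eq:mats}, we find
\begin{equation}\label{eq:RP}
 -\Tr g(H_{12})\ge-\Tr g(H_{11})+c\|\sin A\|^2 .
\end{equation}

Next, decompose $\Tr g(H_{11})$ into the site energies $\tr g(H_{11})_{xx}$. As
$H_{11}=h^A\tau_3+\Delta\tau_1$, these do not change when a gradient is added to $A$
and $\Delta$ is kept fixed. At the site $x$ we may therefore replace $A$ by
$A^{(x)}$. Apply Lemma~\ref{lem:near} with $H=H(\Delta,0)$, which has gap $\delta_1$
by \eqref{eq:gap}, and
\[
 W=(h^{A^{(x)}}-h)\tau_3=W_1+iW_2,
\]
where $W_1$ is real symmetric and $W_2$ is real antisymmetric. Since $H$ is real,
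$\mathrm Dg[iW_2]$ is Hermitian and purely imaginary, so its diagonal vanishes. On
an edge $e=(x',y')$ we have
$|(W_1)_{x'y'}|+|W_{x'y'}|^2\le C\min\{1,|A^{(x)}_e|^2\}$. Therefore
\[
 |\tr g(H_{11})_{xx}-\tr g(H(\Delta,0))_{xx}|\le C\,\tw_x(A).
\]
Sum over $x$ and combine with \eqref{eq:RP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab} for $T>0$]
Let $\delta_1=\min\{\delta/2,\,c_1\delta^2/48\}$. Given $-\delta_1\le\Delta\le U$,
set $\Delta'=\max\{\Delta,\delta_1\}$, and let $N$ be the number of sites where
$\Delta'\ne\Delta$. Then
\[
 \|\Delta'-\Delta^0\|^2\ge\tfrac14\delta^2N,\qquad
 \|\Delta'-\Delta^0\|\ge\tfrac13\|\Delta-\Delta^0\| .
\]
By \eqref{eq:lip}, we have
$|\F(\Delta,A)-\F(\Delta',A)|\le6\delta_1N\le\frac12c_1\|\Delta'-\Delta^0\|^2$.
Applying Lemmas~\ref{lem:dia} and \ref{lem:convex} to $\Delta'$, we obtain
\begin{equation}\label{eq:stab_t}
 \F(\Delta,A)-\F(u^0)\ge c\big(\|\Delta-\Delta^0\|^2+\|\sin A\|^2\big)-C\,\tw(A).
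\end{equation}
By Lemma~\ref{lem:gauge}, this implies \eqref{eq:stab} once $q_0\le1$ is small
enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:meissner}: Meissner Effect}
By \eqref{eq:gap}, there is a constant $\rho_0\in(0,\delta_1]$ such that $H(u)$ has
no spectrum in $(-\delta/2,\delta/2)$ whenever $\|u-u^0\|_\infty\le\rho_0$. For an
integer valued vector potential $n$, we abbreviate $(0,\pi n)$ to $\pi n$. We write
$\tw_i=\tw_x$ if $x$ is the base vertex of $i$.

\begin{lemma}[Locality of the Forces]\label{lem:force}
Let $u$ be real with $\|u-u^0\|_\infty\le\rho_0$. Then
$|\F''(u)_{ij}|\le Ce^{-\gamma r_{ij}}$. Moreover, for all real $w$ and all integer
valued $n$,
\begin{align}
 \big|\big[\F'(u+w+\pi n)-\F'(u)-\F''(u)w\big]_i\big|
 &\le C\sum_je^{-\gamma r_{ij}}w_j^2+C\,\tw_i(n),\label{eq:force}\\
 |\F(u+\pi n)-\F(u)|&\le C\,\tw(n).\label{eq:string}
\end{align}
\end{lemma}
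\begin{proof}
Up to a linear function of $u_i$, the component $\F'(u)_i$ equals
$-\Tr[\partial_iH(u)\,g'(H(u))]$. The matrix $\partial_iH(u)$ is supported on the
site or edge $i$, depends only on $u_i$, and is bounded together with its
derivatives. The bound on $\F''$ thus follows from \eqref{eq:near1}.

Suppose first that $n=0$, and put $\sigma_i=\sum_je^{-\gamma r_{ij}}w_j^2$. At $j$,
the entries of $W=H(u+w)-H(u)$ are $O(|w_j|)$, and they differ from those of
$W'=\sum_jw_j\partial_jH(u)$ by $O(w_j^2)$. By Lemma~\ref{lem:near} and the
Cauchy--Schwarz inequality, the entries at $i$ satisfy
\[
 g'(H(u+w))=g'(H(u))+\mathrm Dg'[W']+O(\sigma_i),\qquad
 \mathrm Dg'[W']=O(\sigma_i^{1/2}).
\]
The bounded matrix $\partial_iH(u+w)$ equals $\partial_iH(u)+O(|w_i|)$, and also
$\partial_iH(u)+w_i\partial_i^2H(u)+O(w_i^2)$. Multiplying these expansions gives
\eqref{eq:force}.

For general $n$, note that $\F$ is invariant under translation by $\pi\nabla\chi$
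and by $2\pi n'$, for integer valued $\chi$ and $n'$. So is $\F'$. Let $x$ be the
base vertex of $i$. We may then replace $n$ by the reduction $\bar n$ of $n^{(x)}$
modulo $2$, which satisfies $|\bar n_e|=\bar n_e^2\le\min\{1,|n^{(x)}_e|^2\}$. Apply
the case already proved to the increment $w+\pi\bar n$, and note that
$|[\F''(u)\bar n]_i|\le C\tw_i(n)$. This proves \eqref{eq:force}.

The site energy $\tr g(H(u+\pi n))_{xx}$ is also unchanged when $n$ is replaced by
$\bar n$. By Lemma~\ref{lem:near}, it differs from $\tr g(H(u))_{xx}$ by at most
$C\tw_x(n)$. This proves \eqref{eq:string}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meissner}]
\textit{Step 1: Locality of $\St^{-1}$.} Following \cite{Thomas}, we apply the
Combes--Thomas argument a second time. By Lemma~\ref{lem:force},
$|\St_{ij}|\le Cq^{-2}e^{-\gamma r_{ij}}$. Fix an index $k$, and let
$\psi_i=2\eta r_{ik}$ with $0<\eta\le\gamma/4$. Since $\St$ is real and symmetric,
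\eqref{eq:S} and the Schur test give
\[
 \langle w,e^{\psi}\St e^{-\psi}w\rangle
 =\sum_{i,j}\St_{ij}\cosh(\psi_i-\psi_j)\,w_iw_j
 \ge(2c_0-C\eta^2q^{-2})\|w\|^2
\]
for real $w$. Take $\eta=c_*q$ with $c_*$ small. Then
$\|e^\psi\St^{-1}e^{-\psi}\|\le c_0^{-1}$, and so
$|[\St^{-1}]_{ik}|\le c_0^{-1}e^{-2\eta r_{ik}}$. For the norm
$\|w\|_\eta=\max_ie^{\eta\dist(i,\Sigma)}|w_i|$, it follows that
\begin{equation}\label{eq:Sinv}
 \|\St^{-1}w\|_\eta\le C_q\|w\|_\eta .
\end{equation}

\textit{Step 2: A screened critical point.} If $\Sigma$ is empty, set $u^*=u^0$.
Otherwise, let $\mathcal R(w)=\F'(u^0+w)-\F''(u^0)w$. Then $u^0+w$ is a critical
point of $\G$ among real configurations if and only if
\begin{equation}\label{eq:fixed}
 w=\St^{-1}\big(q^{-2}\curl^*b-\mathcal R(w)\big).
\end{equation}
By \eqref{eq:force}, $\|\mathcal R(w)\|_\eta\le C\|w\|_\infty\|w\|_\eta$. By
\eqref{eq:Sinv}, the right hand side of \eqref{eq:fixed} therefore has norm at most
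$C_q(\|b\|_\infty+\|w\|_\eta^2)$. For small $b_0$, it maps the ball
$\|w\|_\eta\le2C_q\|b\|_\infty$ into itself. Brouwer's theorem provides a fixed point
$w^*$, and we may assume that $\|w^*\|_\infty\le\rho_0$. Then $u^*=u^0+w^*$ satisfies
the bounds in (ii).

\textit{Step 3: Exclusion of vortices.} As in Ginzburg--Landau theory \cite{SS}, we
expand the energy around the screened state. Let $u$ be as in (iii), and write
$u-u^*=w=(\varphi,a)$. Split $a=\tilde a+\pi n$, with $n$ integer valued and
$|\tilde a|\le\pi/2$, and put $\tilde w=(\varphi,\tilde a)$. The vortices of $u$ are
the plaquettes where $\curl n\ne0$. Since $|\tilde a|\le\frac\pi2|\sin a|$,
\begin{equation}\label{eq:split}
 \|\tilde w\|^2+\|\curl n\|^2\le C\N(w).
\end{equation}
For $t\in[0,1]$, set $u^t=u^0+tw^*$ and
\[
 \Psi(t)=\F(u^t+w)-\F(u^t)-\langle\F'(u^t),\tilde w\rangle
 +\frac1{2q^2}\|\curl a\|^2 .
\]
Expanding the square in \eqref{eq:G} and using $\langle\G'(u^*),\tilde w\rangle=0$,
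we obtain the identity
\begin{equation}\label{eq:identity}
 \G(u)-\G(u^*)=\Psi(1)+\frac{\pi}{q^2}\langle\curl A^*-b,\curl n\rangle .
\end{equation}
Since $\curl n$ is integer valued, its $\ell^1$ norm is at most $\|\curl n\|^2$. The
last term in \eqref{eq:identity} is thus bounded in modulus by
$C_q\|b\|_\infty\N(w)$. Summing \eqref{eq:force} over $i$ gives
\[
 |\Psi'(t)|
 =\big|\langle\F'(u^t+\tilde w+\pi n)-\F'(u^t)-\F''(u^t)\tilde w,\,w^*\rangle\big|
 \le C\|w^*\|_\infty\big(\|\tilde w\|^2+\tw(n)\big).
\]
Therefore
\begin{equation}\label{eq:compare}
 \G(u)-\G(u^*)\ge\Psi(0)-C_q\|b\|_\infty\big(\N(w)+\tw(n)\big).
\end{equation}
The pair field of $u^0+w=u-w^*$ takes values in $[-\delta_1,U]$, and $\F'(u^0)=0$.
Hence $\Psi(0)\ge c_0\N(w)$, by Theorem~\ref{thm:stab}. Also $\tw(n)\le C\N(w)$, by
Lemma~\ref{lem:gauge} and \eqref{eq:split}. After decreasing $b_0$, we obtain (iii).
Statement (i) follows from (iii), gauge invariance and Remark~\ref{rem:model}(i).

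\textit{Step 4: Zero temperature.} For a fixed sample, $\F$ converges uniformly as
$T\downarrow0$. Choose a sequence of temperatures along which $u^0$ and $u^*$
converge. Since no constant depends on $T$, Theorem~\ref{thm:stab} and the estimates
in (ii) and (iii) pass to the limit, and (i) follows as before.
\end{proof}

\section{Proofs: Flux Quantisation}\label{sec:proofs_flux}

\subsection{Preliminaries}
The tube violates \as{G}, but only for long paths. We write $\varepsilon_L$ for any
quantity of the form $Ce^{-cL}$, and we assume that $L$ is large.

\begin{lemma}[Local Gauges in the Tube]\label{lem:gauge2}
In the tube, $\tw(A)\le C\|\curl A\|^2+\varepsilon_L\min\{1,\|A\|^2\}$, where the
norms are taken over $\Lambda$.
\end{lemma}
\begin{proof}
A closed path of length less than $L$ lies in a prism over a planar set without
holes, so it can be filled as in \as{G}. The terms with $r_{xe}\le L/4$ are
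therefore bounded as in Lemma~\ref{lem:gauge}. There are at most $CL^6$ other terms,
and each is at most $CLe^{-\gamma L/4}\min\{1,\|A\|^2\}$.
\end{proof}

Let $\G$ be the functional \eqref{eq:G} on the tube, and let $\Sigma=\partial\Lambda$.
We repeat \S\ref{sec:proofs} with Lemma~\ref{lem:gauge2} in place of
Lemma~\ref{lem:gauge}. By \eqref{eq:stab_t}, the bound \eqref{eq:stab} holds with the
additional error $\varepsilon_L\min\{1,\|A\|^2\}$. Near $u^0$ this error can be
absorbed, so $\F'(u^0)=0$, and \eqref{eq:S} holds with a smaller constant. Steps 1
and 2 are then unchanged.

By \as{AX} and \as{TB}, axial translations and the reflection $x_3\mapsto-x_3$
preserve $h$. They also preserve $b$ and, by Lemma~\ref{lem:convex}, $u^0$. We may
thus apply Brouwer's theorem within the invariant subspace. The resulting $A^*$ is
independent of $x_3$ and has no axial component.

Finally, suppose that $C_qb_0\le1$. Then \eqref{eq:compare} and \eqref{eq:string}
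give, for small $b_0$,
\begin{align}
 \G(u)&\ge\G(u^*)+c\,\N(u-u^*)-\varepsilon_L
 &&\text{if }0\le\Delta\le U/2,\label{eq:low}\\
 \G(u^*+\pi n)&\le\G(u^*)+\varepsilon_L
 &&\text{if $n$ is integer valued and }\curl n=0\text{ in }\Lambda.\label{eq:up}
\end{align}

These statements extend to $T=0$ as in Step 4. So do \eqref{eq:Sinv}, and
\eqref{eq:force} for $u=u^0$ and $\|w\|_\infty\le\rho_0$. Indeed, $h^{\pi n}$ is real,
so $H(u^0+w+\pi n)$ is gapped by \eqref{eq:gap}, and at gapped points the derivatives
of $\F$ converge as $T\downarrow0$.

\subsection{Proof of Theorem~\ref{thm:flux}: Flux Quantisation}
\textit{Step 1: Existence.} Take a minimising sequence with $|\Delta|\le U/2$. By
adding a curl-free field with values in $2\pi\mathbb Z$, we may assume that the
circulation along one fixed axial loop lies in $[0,2\pi)$. We may also assume that
$A$ vanishes on a fixed spanning tree of $\mathbb X$. The energy then bounds each
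$A_e$. By a diagonal argument and Fatou's lemma, a minimiser exists. Let
$u=(\Delta,A)$ be any minimiser, in a gauge where $0\le\Delta\le U/2$.

\textit{Step 2: Energy comparison.} Write $\G^{\rm tube}=\G+\mathcal M$, where
$\mathcal M$ is the magnetic energy of the plaquettes not contained in $\Lambda$. Let
$\Phi(A)$ be the circulation of $A$ around the rim of the hole, averaged over the $L$
layers. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:hole}
 \mathcal M(A)\ge\frac{(\Phi(A)-4L^2b_3)^2}{8q^2L}.
\end{equation}
A vector potential on $\Lambda$ that is independent of $x_3$ and has no axial
component can be extended so that equality holds: take the field to be constant in
the hole and equal to $b$ outside the tube.

Let $n^\circ$ equal $1$ on the edges that cross a fixed radial half-plane
anticlockwise, and $0$ on edges that do not cross it. Then $\curl n^\circ=0$ in
$\Lambda$ and $\Phi(n^\circ)=1$. Choose $k\in\mathbb Z$ with
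$|\Phi(A^*)+\pi k-4L^2b_3|\le\pi/2$, and use the extension of $u^*+\pi kn^\circ$ as a
trial state. By \eqref{eq:low} and \eqref{eq:up},
\begin{equation}\label{eq:budget}
 c\,\N(u-u^*)+\mathcal M(A)\le\frac{(\pi/2)^2}{8q^2L}+\varepsilon_L .
\end{equation}

Write $u-u^*=\tilde w+\pi n$ on $\Lambda$, as in \eqref{eq:split}. Then
$\|\tilde w\|^2+\|\curl n\|^2\le C_q/L$. For large $L$, integrality forces
$\curl n=0$. Hence $n$ has the same circulation $m\in\mathbb Z$ along all the paths in
(ii), and
\[
 \Phi(A)=\pi m+\Phi(A^*)+\Phi(\tilde a),\qquad
 |\Phi(A^*)|\le C_qL|b_3|,\qquad
 |\Phi(\tilde a)|\le\sqrt8\,\|\tilde a\|\le C_qL^{-1/2}.
\]
By \eqref{eq:hole} and \eqref{eq:budget}, we also have
$|\Phi(A)-4L^2b_3|\le\pi/2+\varepsilon_L$. This proves (iii).

\textit{Step 3: Exponential decay.} On $\Lambda$ we have $u=u^0+\hat w+\pi n$, where
$\hat w=w^*+\tilde w$ satisfies $\|\hat w\|_\infty\le C_q(|b_3|+L^{-1/2})$. This is at
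most $\rho_0$ for small $b_0$ and large $L_0$. Since $\curl n=0$, the Euler--Lagrange
equations at the sites and edges of $\Lambda$ read
\[
 \St\hat w=J-\big(\F'(u^0+\hat w+\pi n)-\F''(u^0)\hat w\big).
\]
Here $J$ consists of $q^{-2}\curl^*b$ and the contribution of $\mathcal M$. It is
supported on $\partial\Lambda$, and $\|J\|_\infty\le C_q(|b_3|+L^{-1/2})$ by
\eqref{eq:budget}. Lemma~\ref{lem:gauge2} gives $\tw(n)\le\varepsilon_L$, and
$\dist(i,\partial\Lambda)\le L$ for all $i$. Hence \eqref{eq:force} and
\eqref{eq:Sinv} imply
\[
 \|\hat w\|_\eta\le C_q\big(|b_3|+L^{-1/2}
 +\|\hat w\|_\infty\|\hat w\|_\eta+e^{\eta L}\varepsilon_L\big).
\]
Recall that $\eta=c_*q$. If $q_0$ is small, then
$e^{\eta L}\varepsilon_L\le CL^{-1/2}$. If $b_0$ is small and $L_0$ is large, the
quadratic term can be absorbed. Therefore $\|\hat w\|_\eta\le C_q(|b_3|+L^{-1/2})$.

Writing $\hat w=(\hat\varphi,\hat a)$, we have
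$\Delta=\Delta^0+\hat\varphi\ge\delta/2$ and $\curl A=\curl\hat a$ in $\Lambda$, while
$\sum_{e\in\ell}A_e=\pi m+\sum_{e\in\ell}\hat a_e$. This proves (i) and (ii). \qed

\end{document}
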